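\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,natbib,framed,times,geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{open}{Open Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vc}{\mathtt{vc}}
\newcommand{\lr}{\mathtt{lr}}
\newcommand{\cl}{\mathtt{cl}}
\newcommand{\head}{\mathtt{head}}

\title{Shortest Paths Obstruct Embeddings and Covers of VC Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chase, Chornomaz, Hanneke, Moran, and Yehudayoff proved that embedding a concept class in an extremal class can increase its VC dimension exponentially. They asked whether the increase is bounded by any function. We show that it is not, even after two substantial relaxations of the task. The host may be any partial cube, that is, any isometric subgraph of the hypercube, and it only has to contain a polynomially small fraction of the concepts.

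Specifically, for every $k$ and every $n\geq 2^{2^{O(k)}}$ we construct a class of VC dimension at most two on $n$ points, such that every partial cube of VC dimension less than $k$ contains at most an $n^{-4^{-k}}$ fraction of its concepts. Thus, embedding a class of VC dimension two may require dimension $\Omega(\log\log n)$, and covering it by partial cubes of bounded dimension may require $n^{\Omega(1)}$ of them.

Closing our classes under intersections keeps their VC dimension at most two, which refutes a published embedding theorem for intersection-closed classes. Their list replicability number is at most five, so the known topological obstructions do not detect them. The proof is elementary, and uses linear algebra over a finite field and the Sauer-Shelah-Perles inequality.
\end{abstract}

\section{Introduction and Main Results}

Many tasks in learning theory are monotone: a learner or a compression scheme for a class also works for each of its subclasses. This suggests solving such a task for highly structured classes first, and then placing every other class inside a structured one. The price of the reduction is the increase in VC dimension.

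For sample compression, the structured classes of choice have been maximum and extremal classes. \citet{chase24} showed that here the price can be exponential. Their examples do not exclude three weaker forms of the reduction. The price might still be bounded by some function of the VC dimension. It might drop if one uses a broader family of structured classes. And it might drop if the class is first split into parts that are embedded separately.

This paper excludes all three at once. The only property of the host class that we use is that any two of its concepts are joined by a shortest path inside it.

\subsection{Extremal Classes and Partial Cubes}

All domains are finite, concepts are identified with subsets of the domain, and logarithms are in base two. A class $\C\subseteq 2^X$ \emph{shatters} $A\subseteq X$ if every subset of $A$ is a \emph{trace} $c\cap A$ of some $c\in\C$. The VC dimension $\vc(\C)$ is the maximum size of a shattered set. By the Sauer-Shelah-Perles inequality \citep{sauer72,shelah72},
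\begin{equation}\label{eq:ssp}
|\{c\cap A: c\in\C\}|\leq (|A|+1)^{\vc(\C)}\qquad\text{for all }A\subseteq X.
\end{equation}
Every class $\C$ shatters at least $|\C|$ sets \citep{pajor85}, and it is \emph{extremal} (or ample, or lopsided) if it shatters exactly $|\C|$ sets. Maximum classes, which have $\sum_{i\leq \vc(\C)}\binom{|X|}{i}$ concepts, are extremal.

\begin{definition}[Partial Cubes]
A class $\E\subseteq 2^X$ is a \emph{partial cube} if any two concepts $z,z'\in\E$ are joined by a \emph{shortest path} in $\E$. This is a sequence of concepts of $\E$ that leads from $z$ to $z'$ by flipping the points of $z\triangle z'$ one at a time, each exactly once.
\end{definition}

Every extremal class is a partial cube \citep{lawrence83,bandelt06}. So are the sets of topes of oriented matroids and of complexes of oriented matroids; see \citet{chepoi20} for these and many further examples. The restriction of a partial cube to a subset of the domain is again a partial cube. Hence the lower bounds below also hold if the host may use additional domain points.

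\subsection{Embeddings and Covers}

The sample compression conjecture asserts that every class of VC dimension $d$ has a compression scheme of size $O(d)$ \citep{floyd95}. Schemes of nearly quadratic size were recently found by \citet{cai26}. Size $d$ is achievable for maximum classes \citep{floyd95}, for extremal classes \citep{moran16}, and for complexes of oriented matroids \citep{chepoi21}. The conjecture would therefore follow if every class were contained in one of these, of dimension $O(d)$. It would even suffice to \emph{cover} every class by $2^{O(d)}$ of them, since the compressor can name the one it uses; this variant is discussed in \citet{chepoi20}.

\citet{rubinstein15} showed that embedding in a maximum class may roughly double the dimension. The closest earlier result to ours is that of \citet{chase24}: some class of VC dimension $d$ lies in no extremal class of dimension below $2^d-1$. Their first open question is whether some dimension $f(d)$ always suffices. Their class can be taken to have fewer than $2^{d+1}$ concepts, so it places no restriction on covers.

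\begin{framed}
\begin{mainthm}[Main Result I]\label{t:a}
There is a constant $C$ such that for every $k\geq 1$ and every $n\geq 2^{Ck^28^k}$ there is a class $\C_{k,n}\subseteq 2^{[n]}$ with $\vc(\C_{k,n})\leq 2$ and the following property. Every partial cube $\E\subseteq 2^{[n]}$ with $\vc(\E)<k$ satisfies
\[
|\E\cap\C_{k,n}|\leq n^{-4^{-k}}\,|\C_{k,n}|.
\]
Moreover, the closure of $\C_{k,n}$ under intersections also has VC dimension at most $2$.
\end{mainthm}
\end{framed}

In particular, every partial cube that contains $\C_{k,n}$ has VC dimension at least $k$, so $f(2)$ does not exist. Dimension two is the smallest possible, because classes of VC dimension one extend to extremal classes of VC dimension one (see, e.g., \citealp{chornomaz25}).

As for covers, at least $n^{4^{-k}}$ partial cubes of dimension less than $k$ are needed to cover $\C_{k,n}$. For fixed $k$ this is polynomial in $n$, while $O(n^2)$ single concepts always suffice. For $k=\lfloor\frac14\log\log n\rfloor$ and large $n$, it is still at least $2^{\sqrt{\log n}}$.

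The lower bound adds up over products, which gives the following rate.

\begin{framed}
\begin{mainthm}[Main Result II]\label{t:b}
For every fixed $d\geq 2$ and all large $n$, there is an intersection-closed class $\C\subseteq 2^{[n]}$ with $\vc(\C)\leq d$ such that every partial cube $\E\supseteq\C$ has
\[
\vc(\E)\geq \bigl(\tfrac13-o(1)\bigr)\lfloor d/2\rfloor\log\log n .
\]
\end{mainthm}
\end{framed}

\subsection{Topological Obstructions}

The argument of \citet{chase24} is topological. It shows that an extremal class $\E\supseteq\C$ has $\vc(\E)\geq(\vc^\star(\C)-1)/2$, where $\vc^\star(\C)<2^{\vc(\C)+1}$ is the dual VC dimension. \citet{chornomaz25} proved that $\vc(\E)\geq(\mathtt{sd}(\C)+1)/2$, where $\mathtt{sd}$ is the spherical dimension. \citet{blondal25} proved that $\lr(\E)\leq\vc(\E)+1$, and hence $\vc(\E)\geq\lr(\C)-1$, for the following parameter, which they characterize as a covering dimension.

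\begin{definition}[List Replicability]
The \emph{list replicability number} $\lr(\C)$ is the least $L$ such that for all $\varepsilon,\delta>0$ there is a learner, with a fixed sample size, that has the following property. For every distribution realizable by $\C$ there is a list of at most $L$ hypotheses, each of error at most $\varepsilon$, that contains the learner's output with probability at least $1-\delta$.
\end{definition}

\begin{framed}
\begin{mainthm}[Main Result III]\label{t:c}
The classes $\C_{k,n}$ of Theorem~\ref{t:a}, and their closures under intersections, have list replicability number at most $5$.
\end{mainthm}
\end{framed}

Consequently, their spherical dimension is at most $7$ \citep{chornomaz25} and their $\mathbb{Z}_2$-index is at most $9$ \citep{blondal26}. None of the three lower bounds above exceeds $4$ on these classes. The least dimension of an extremal superclass is thus not bounded by any function of these parameters.

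\subsection{Intersection-Closed Classes}

\citet[Theorem~4.4]{rubinstein22} state that every intersection-closed class of VC dimension $d$ is contained in an intersection-closed partial cube of dimension at most $11d$, which is then extremal. This statement is quoted in \citet{chase24} and used in \citet{blondal26}. Theorem~\ref{t:a} shows that it is false, and Example~\ref{ex:rr} identifies the step of its proof that fails.

Our last result is a weaker substitute. The \emph{height} of an intersection-closed class is the largest $H$ for which it contains a chain $c_0\subsetneq c_1\subsetneq\dots\subsetneq c_H$.

\begin{framed}
\begin{mainthm}\label{t:d}
\begin{enumerate}
\item Every intersection-closed class $\C\subseteq 2^{[n]}$ of VC dimension $d$ and height $H$ is contained in an extremal class of VC dimension at most $\min\{H,\,3\sqrt{dn}\}$.
\item The closure of $\C_{k,n}$ under intersections has height at most $2k$. Hence the bound $H$ is tight up to a factor of two, already for VC dimension two.
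\end{enumerate}
\end{mainthm}
\end{framed}

We do not determine the worst-case growth in terms of $n$. Even for intersection-closed classes, our bounds leave a gap between $\log\log n$ and $\sqrt n$.

\begin{open}
Is every class of VC dimension two on $n$ points contained in an extremal class, or at least in a partial cube, of VC dimension $(\log n)^{O(1)}$?
\end{open}

\paragraph{Organization.}
Section~\ref{sec:main} proves Theorem~\ref{t:a}, and Section~\ref{sec:examples} gives three small examples. Section~\ref{sec:proofs} proves Theorems~\ref{t:b}, \ref{t:c}, and~\ref{t:d}. Section~\ref{sec:discussion} discusses the limits of the method.

\section{Main Proof}\label{sec:main}

Our classes are built from cosets of subspaces.

\begin{definition}[Subspace Systems]
A \emph{system} over the prime field $\F_p$ consists of a finite set $V$ of \emph{types}, a finite-dimensional vector space $G$, and a subspace $W_v\subseteq G$ for each $v\in V$. The \emph{zero set} of $g\in G$ is $Z(g)=\{v\in V: g\in W_v\}$.

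The \emph{class of the system with $N$ copies} has the domain
\[
X=\{(v,i,g+W_v): v\in V,\ i\in[N],\ g\in G\}
\]
and the concepts $c_g=\{(v,i,g+W_v): v\in V,\ i\in[N]\}$, for $g\in G$.
\end{definition}

The first coordinate of a point is its type. For $c\subseteq X$ and $T\subseteq V$, let $c[T]$ be the set of points of $c$ whose type is in $T$. Each $c_g$ has $N$ points of each type, and
\begin{equation}\label{eq:meet}
c_g\cap c_{g'}=c_g[Z(g-g')].
\end{equation}

The lower bound is governed by the following recursive notion. Informally, $J$ is the set of types on which information has already been stored, and $L$ is the set of types that are still available.

\begin{definition}[Depth]\label{def:depth}
Every pair $(J,L)$ with $J\subseteq L\subseteq V$ is \emph{$0$-deep}. Such a pair is \emph{$(j+1)$-deep} if there are a vector $e\in G$ with $J\subseteq Z(e)$ and a non-empty set $U\subseteq L\setminus Z(e)$ such that
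\[
\bigl(J\cup\{v\},\ (L\cap Z(e))\cup U\bigr)\quad\text{is $j$-deep for every }v\in U.
\]
The system is \emph{$k$-deep} if $(\emptyset,V)$ is $k$-deep.
\end{definition}

The proof has two parts. The first shows that depth is an obstruction.

\begin{proposition}\label{p:criterion}
Consider a $k$-deep system over $\F_p$ with $w$ types, where $k\geq1$, and its class with $N=(2^{k+1}w)^k$ copies. Let $m=wN$. If $\E\subseteq 2^X$ is a partial cube with $\vc(\E)<k$, then $c_g\in\E$ for at most an $m^{k+1}/p$ fraction of the vectors $g\in G$.
\end{proposition}

The second shows that large depth is compatible with VC dimension two.

\begin{proposition}\label{p:system}
Let $h\geq 0$ and $w_h=4^{2^h-1}$. For every prime $p\geq w_h$ there is an $(h+1)$-deep system $\Sy_h$ over $\F_p$ with $w_h$ types and $\dim G=4^h$. For any number of copies, its concepts $c_g$ are distinct, and the closure of its class under intersections has VC dimension at most $2$.
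\end{proposition}

Theorem~\ref{t:a} follows by combining them. Put $h=k-1$, $r=4^h$, and $M=m^{k+1}$, where $m$ is as in Proposition~\ref{p:criterion} with $w=w_h$. The number $M$ does not depend on $p$, and $\log M=O(k^22^k)$. So for a suitable constant $C$, the assumption on $n$ gives $n\geq(4M^2)^{r+1}$. By Bertrand's postulate there is a prime $p$ with $p^{r+1}\leq n\leq(2p)^{r+1}$, and then $p\geq 2M^2$.

The class of $\Sy_h$ over $\F_p$, with $N$ copies, has at most $mp^r\leq n$ domain points. Let $\C_{k,n}$ be this class, padded with points that lie in no concept. Given a partial cube of VC dimension less than $k$, apply Proposition~\ref{p:criterion} to its restriction to $X$. The fraction of $\C_{k,n}$ that it contains is at most
\[
M/p\leq(2p)^{-1/2}\leq n^{-1/(2r+2)}\leq n^{-4^{-k}}.
\]

\subsection{Depth Is an Obstruction}

\begin{proof}[Proof of Proposition~\ref{p:criterion}]
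Fix vectors $e$ and sets $U$ that witness the depth, one choice for each pair reached in the recursion. Let $R$ be the set of vectors used. Then $|R|\leq 1+w+\dots+w^{k-1}\leq kw^{k-1}$, and $0\notin R$ because $Z(0)=V$. Call $g\in G$ \emph{good} if for every $e\in R$ and every $z\in\E$ with $|z|\leq 2^km$, there is $z'\in\E$ with
\begin{equation}\label{eq:erase}
|z'|\leq|z|\qquad\text{and}\qquad z'\cap c_g=z\cap c_g[Z(e)].
\end{equation}
We show that most vectors are good, and that $c_g\notin\E$ for every good $g$.

\medskip\noindent\emph{Most vectors are good.}
Fix $e\in R$ and an affine line $\Lambda=g_0+\F_pe$. By \eqref{eq:meet}, the set $A=c_g[Z(e)]$ is the same for all $g\in\Lambda$, and the $p$ sets $c_g\setminus A$ are pairwise disjoint.

For each trace of $\E$ on $A$, choose a concept of $\E$ of minimum size with this trace, and keep it if its size is at most $2^km$. By \eqref{eq:ssp}, the kept concepts cover at most $2^km(m+1)^{k-1}$ points. So they meet $c_g\setminus A$ for at most this many $g\in\Lambda$. For every other $g\in\Lambda$ and every $z\in\E$ with $|z|\leq 2^km$, the concept chosen for the trace $z\cap A$ was kept, and it satisfies \eqref{eq:erase}.

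The lines in direction $e$ partition $G$. Summing over $e\in R$, the fraction of vectors that are not good is at most
\[
\frac{kw^{k-1}\cdot 2^km(2m)^{k-1}}{p}\leq\frac{Nm^k}{p}\leq\frac{m^{k+1}}{p}.
\]

\medskip\noindent\emph{If $g$ is good then $c_g\notin\E$.}
Fix a good $g$. We prove the following claim by downward induction on $j\in\{0,\dots,k\}$.
\begin{quote}
Let $(J,L)$ be a pair reached after $j$ steps of the recursion. Let $z\in\E$ satisfy $|z|\leq 2^jm$ and contain at least $N/2^j$ points of $c_g$ of each type in $L$. Then the concepts of $\E$ that agree with $z$ on $c_g[J]$ have at least $(N/2^k)^{k-j}$ distinct traces on $c_g$.
\end{quote}
For $j=k$, the concept $z$ itself suffices. For $j<k$, let $e$ and $U$ be the witnesses for $(J,L)$. Take $z'$ as in \eqref{eq:erase}, and a shortest path in $\E$ from $z$ to $z'$. Every concept on this path is contained in $z\cup z'$, so it has size at most $2^{j+1}m$. Within $c_g$, the path only deletes points. It deletes no point whose type is in $Z(e)$, and it eventually deletes every point of $z\cap c_g[U]$.

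Put $s=N/2^{j+1}$. Let $v$ be the first type in $U$ to lose $s$ points of $c_g$ along the path, and let $z_1,\dots,z_s$ be the concepts immediately after these $s$ deletions. In each $z_i$, every type in $U$ has lost at most $s$ of its at least $2s$ points in $c_g$. Hence $z_i$ contains at least $s$ points of $c_g$ of each type in $(L\cap Z(e))\cup U$.

By induction, the concepts that agree with $z_i$ on $c_g[J\cup\{v\}]$ have at least $(N/2^k)^{k-j-1}$ traces on $c_g$. They all agree with $z$ on $c_g[J]$, since $J\subseteq Z(e)$. Traces obtained from different $i$ differ on $c_g[\{v\}]$. As $s\geq N/2^k$, the claim follows.

If $c_g\in\E$, then the claim applies with $j=0$ and $z=c_g$. Together with \eqref{eq:ssp}, it gives
\[
(N/2^k)^k\leq(m+1)^{k-1}\leq(2wN)^{k-1}.
\]
Thus $N\leq 2^{k^2}(2w)^{k-1}$, which contradicts $N=2^{k^2}(2w)^k$.
\end{proof}

\subsection{Deep Systems of VC Dimension Two}

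We define $\Sy_h$, with types $V_h$ and space $G_h$, by recursion. The system $\Sy_0$ has one type, $G_0=\F_p$, and the subspace of this type is $\{0\}$.

Let $h\geq1$, write $w=w_{h-1}$, and identify $V_{h-1}$ with $\{0,\dots,w-1\}$. Set
\[
V_h=\{0,\dots,2w-1\}^2,\qquad G_h=(G_{h-1})^4.
\]
Then $|V_h|=4w^2=w_h$, and the numbers $0,\dots,2w-1$ are distinct in $\F_p$. For $(a,b)\in V_h$ let $s=(a+b)\bmod 2w$, and define
\[
W_{(a,b)}=
\begin{cases}
\{(x,ax,y,by): x\in W_s,\ y\in G_{h-1}\}&\text{if }s<w,\\
\{(x,ax,y,by): x\in G_{h-1},\ y\in W_{s-w}\}&\text{if }s\geq w.
\end{cases}
\]

A \emph{line} of the grid $V_h$ is a row ($a$ is fixed) or a column ($b$ is fixed). We split each line $B$ into a \emph{head} and a \emph{body}, identify the body with $V_{h-1}$, and define an injective linear map $\iota_B\colon G_{h-1}\to G_h$, as follows.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Line $B$ & Head & Body & Identification with $V_{h-1}$ & $\iota_B(x)$\\ \hline
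Row $a$ & $s\geq w$ & $s<w$ & $(a,b)\mapsto s$ & $(x,ax,0,0)$\\ \hline
Column $b$ & $s<w$ & $s\geq w$ & $(a,b)\mapsto s-w$ & $(0,0,x,bx)$\\ \hline
\end{tabular}
\end{center}
Every type lies in the head of one of its two lines, and in the body of the other. The images of different maps $\iota_B$ meet only in $0$.

\begin{lemma}\label{l:zero}
Let $h\geq 1$ and $0\neq g\in G_h$. If $g=\iota_B(x)$, then $Z(g)=\head(B)\cup Z(x)$, where $Z(x)$ is viewed as a subset of the body of $B$. If $g$ is in the image of no $\iota_B$, then $|Z(g)|\leq 1$.
\end{lemma}

\begin{proof}
Write $g=(g_1,g_2,g_3,g_4)$, and suppose that $g\in W_{(a,b)}$. If $(g_1,g_2)\neq0$, then $g_1\neq0$ and the equation $g_2=ag_1$ determines $a$. Likewise, if $(g_3,g_4)\neq0$, then $b$ is determined. So $|Z(g)|\leq1$ if both halves of $g$ are non-zero. If the second half is zero and $Z(g)\neq\emptyset$, then $g=\iota_B(g_1)$ for a row $B$. For any $g$ of this form we have $Z(g)\subseteq B$, and the formula is read off the definition of $W_{(a,b)}$. Columns are symmetric.
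\end{proof}

In particular, $Z(g)\neq V_h$ for $g\neq0$. Moreover, if $g\neq0$ and $Z(g)$ contains two types of a line $B$, then $g$ is in the image of $\iota_B$.

We unfold the recursion into a rooted tree. A node $\tau$ at level $j\leq h$ carries a set $V_\tau\subseteq V_h$ that is identified with $V_{h-j}$, a set $A_\tau\subseteq V_h\setminus V_\tau$, and an injective linear map $\iota_\tau\colon G_{h-j}\to G_h$. At the root these are $V_h$, $\emptyset$, and the identity. If $j<h$, then $\tau$ has one child $\sigma$ for each line $B_\sigma\subseteq V_\tau$. The set $V_\sigma$ is the body of $B_\sigma$, and
\[
A_\sigma=A_\tau\cup\head(B_\sigma),\qquad \iota_\sigma=\iota_\tau\circ\iota_{B_\sigma}.
\]
By Lemma~\ref{l:zero} and induction on the level,
\begin{equation}\label{eq:tree}
Z(\iota_\tau(x))=A_\tau\cup Z(x)\qquad\text{for }x\neq0,
\end{equation}
where $Z(x)$ is viewed as a subset of $V_\tau$.

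\begin{proof}[Proof of Proposition~\ref{p:system}]
The concepts are distinct by \eqref{eq:meet}, since $Z(g)\neq V_h$ for $g\neq0$.

\medskip\noindent\emph{Depth.}
Every $\Sy_i$ has a vector with an empty zero set: any non-zero vector if $i=0$, and $(0,y,0,0)$ with $y\neq0$ otherwise. By \eqref{eq:tree}, each node $\tau$ therefore has a vector $e_\tau$ with $Z(e_\tau)=A_\tau$.

We show by downward induction on the level $j$ of $\tau$ that every pair $(J,L)$ with $J\subseteq A_\tau$ and $V_\tau\subseteq L$ is $(h+1-j)$-deep. Use $e=e_\tau$ and $U=V_\tau$ in Definition~\ref{def:depth}. If $j=h$, there is nothing more to check. If $j<h$, then each $v\in V_\tau$ lies in $\head(B_\sigma)$ for some child $\sigma$. Then $J\cup\{v\}\subseteq A_\sigma$ and $V_\sigma\subseteq U$, so the induction hypothesis applies. At the root we obtain that $\Sy_h$ is $(h+1)$-deep.

\medskip\noindent\emph{VC dimension.}
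Suppose that the closure shatters three points. They lie in a common $c_g$, and for each of them some $c_{g'}$ omits it and contains the other two. By \eqref{eq:meet}, there are three distinct types $v_1,v_2,v_3$ and non-zero vectors $g_1,g_2,g_3$ such that
\[
v_i\in Z(g_j)\iff i\neq j.
\]
We show by induction on $h$ that this is impossible. For $h=0$ there is only one type. For $h\geq1$, Lemma~\ref{l:zero} shows that any two of the three types share a line. In a grid, this forces all three to lie on one line $B$. Hence $g_j=\iota_B(x_j)$ for every $j$. All three zero sets contain $\head(B)$, so the three types lie in the body. Together with $x_1,x_2,x_3$, they form the same configuration in $\Sy_{h-1}$.
\end{proof}

\section{Examples}\label{sec:examples}

The first two examples illustrate depth in familiar systems, where it equals the VC dimension.

\begin{example}[Coordinate hyperplanes]\label{ex:coord}
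Let $V=[k]$, $G=\F_p^k$, and $W_v=\{g: g_v=0\}$. Every subset of $V$ is a zero set. Taking $Z(e)=J$ and $U=V\setminus J$ at each step shows that the system is $k$-deep. Its class has VC dimension $k$.
\end{example}

\begin{example}[Lines in a plane]\label{ex:lines}
Let $G=\F_p^2$, and let the $W_v$ be two or more distinct one-dimensional subspaces. The domain points are copies of affine lines, and $c_g$ consists of the lines through $g$. The class has VC dimension two. The system is not $3$-deep: after two steps $J$ contains two types, and the only zero set that contains both is $V$.
\end{example}

The systems $\Sy_h$ combine the two behaviors. Two types on no common line determine $g$, as in Example~\ref{ex:lines}. However, once a type is chosen, we restrict the next choice to the body of the line whose head contains it. The chosen types then stay inside a proper zero set for $h$ steps, as in Example~\ref{ex:coord}.

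\begin{example}[Adding one round of shortest paths]\label{ex:rr}
The construction of \citet{rubinstein22} fixes an arbitrary order on the domain. For every two concepts $c'\subseteq c$, it adds the path from $c$ to $c'$ that deletes points in increasing order. Their Lemma~4.5 asserts that the result is intersection-closed. For $\C=\{\emptyset,\{1,2\},\{1,2,3,4\}\}$, the added concepts are
\[
\{2,3,4\},\quad\{3,4\},\quad\{4\},\quad\{1,2,4\},\quad\{2\}.
\]
The intersection $\{2,3,4\}\cap\{1,2,4\}=\{2,4\}$ is missing. There is also no shortest path from $\{1,2,4\}$ to $\{4\}$.
\end{example}

\section{Proofs of the Remaining Results}\label{sec:proofs}

\subsection{Products}

The \emph{sum} of two systems has the types $V^1\sqcup V^2$ and the space $G^1\oplus G^2$. Its subspaces are $W_v\oplus G^2$ for $v\in V^1$, and $G^1\oplus W_v$ for $v\in V^2$. Its class is the product of the two classes, on disjoint domains.

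\begin{lemma}\label{l:sum}
The sum of a $k_1$-deep system and a $k_2$-deep system is $(k_1+k_2)$-deep.
\end{lemma}

\begin{proof}
The zero set of $(0,e)$ is $V^1\cup Z(e)$. By induction on $j$, if $(J,L)$ is $j$-deep in the second system, then $(J_1\cup J,L_1\cup L)$ is $j$-deep in the sum for all $J_1\subseteq L_1\subseteq V^1$. In particular, $(J_1,L_1\cup V^2)$ is $k_2$-deep.

This is the base case of a second induction, which uses the vectors $(e,0)$ with zero sets $Z(e)\cup V^2$. It shows that if $(J_1,L_1)$ is $j$-deep in the first system, then $(J_1,L_1\cup V^2)$ is $(j+k_2)$-deep in the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:b}]
Take the sum of $t=\lfloor d/2\rfloor$ copies of $\Sy_h$. It has $tw_h$ types and is $k$-deep for $k=t(h+1)$. Choose $N$ and $m$ as in Proposition~\ref{p:criterion}, and a prime $p$ with $m^{k+1}<p\leq 2m^{k+1}$. Every partial cube that contains the resulting class has VC dimension at least $k$.

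Let $\C$ be the closure of this class under intersections. It is contained in a product of $t$ classes of VC dimension at most two, so $\vc(\C)\leq d$. Each subspace has codimension at most $4^h$, so the domain has at most $mp^{4^h}=2^{O_d(h^28^h)}$ points. The largest $h$ for which this is at most $n$ satisfies $h\geq(\frac13-o(1))\log\log n$. It remains to pad the domain.
\end{proof}

\subsection{List Replicability}

We return to the tree of $\Sy_h$, and write $\sigma\preceq\tau$ if $\sigma$ is $\tau$ or an ancestor of $\tau$. For $0\neq e\in G_h$, the nodes $\tau$ with $e$ in the image of $\iota_\tau$ form a path from the root. Let $\tau(e)$ be its last node.

\begin{lemma}\label{l:path}
Let $0\neq e\in G_h$.
\begin{enumerate}
\item If $\tau\preceq\tau(e)$, then $A_\tau\subseteq Z(e)\subseteq A_\tau\cup V_\tau$. Moreover, $Z(e)\cap V_\tau$ has at most one element or is contained in $B_\sigma$ for a child $\sigma$ of $\tau$.
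\item If $\sigma$ is not the root and $|Z(e)\cap B_\sigma|\geq2$, then $\sigma\preceq\tau(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from \eqref{eq:tree} and Lemma~\ref{l:zero}. For the second, let $\tau$ be the last common ancestor of $\sigma$ and $\tau(e)$, and write $e=\iota_\tau(x)$. Suppose that $\tau\neq\sigma$, and let $\sigma'\preceq\sigma$ be a child of $\tau$. Since $B_\sigma\subseteq B_{\sigma'}$, the set $Z(x)$ contains two types of the line $B_{\sigma'}$. So $x$ is in the image of $\iota_{B_{\sigma'}}$. This gives $\sigma'\preceq\tau(e)$, contrary to the choice of $\tau$.
\end{proof}

The next learner extends the one of \citet{blondal26} for projective planes by a rounding step along the tree.

\begin{proof}[Proof of Theorem~\ref{t:c}]
It suffices to treat the closure. Fix a distribution that is realized by $c=\bigcap_{g\in\Gamma}c_g$, where $\emptyset\neq\Gamma\subseteq G_h$. Let $\mu(v)$ be the probability that an example is positive and has type $v$, and let $\hat\mu$ be its empirical estimate. Put $\gamma=\varepsilon/7$ and $\eta=\gamma/(4h+4)$. Call a sample \emph{accurate} if $\|\hat\mu-\mu\|_1\leq\eta$. We take the sample large enough to be accurate with probability at least $1-\delta$, for every distribution.

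\medskip\noindent\emph{The learner.}
Call $g$ \emph{consistent} if $c_g$ contains all positive examples in the sample. Every $g\in\Gamma$ is consistent. If only one $g$ is consistent, output $c_g$, which equals $c$.

Otherwise, let $e$ be the difference of any two distinct consistent vectors. The support of $\hat\mu$ is contained in $Z(e)$. For $T\subseteq V_h$, define
\[
q(T)=\min_{v\in V_h}\hat\mu(T\setminus\{v\}).
\]
This function is monotone in $T$. By Lemma~\ref{l:path}, every node $\sigma$ with $q(B_\sigma)>0$ satisfies $\sigma\preceq\tau(e)$. So these nodes form a path $\sigma_1,\dots,\sigma_\ell$ that descends from the root $\sigma_0$, and $q(B_{\sigma_i})$ is non-increasing in $i$.

Let $\varphi$ be $0$ on $[0,\gamma]$, be $1$ on $[2\gamma,\infty)$, and be linear in between. Set
\[
j=\Bigl\lceil\sum_{i=1}^{\ell}\varphi\bigl(q(B_{\sigma_i})\bigr)\Bigr\rceil,\qquad
\tau=\sigma_j,\qquad
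T=A_\tau\cup\{v\in V_\tau:\hat\mu(v)>4\gamma\}.
\]
Output $c_g[T]$ for any consistent $g$.

\medskip\noindent\emph{The error.}
For every choice of $e$ we have $\tau\preceq\tau(e)$, and hence $T\subseteq Z(e)$. So $c_g[T]$ is the same for all consistent $g$, and it equals $c[T]$. Its error is $\mu(V_h\setminus T)$.

Every child $\sigma$ of $\tau$ has $q(B_\sigma)<2\gamma$, since otherwise the sum that defines $j$ would be at least $j+1$. By the first item of Lemma~\ref{l:path}, $\hat\mu$ is supported on $A_\tau\cup V_\tau$, and
\begin{equation}\label{eq:q}
q(V_\tau)<2\gamma.
\end{equation}
Therefore $\hat\mu(V_h\setminus T)\leq6\gamma$. On an accurate sample, the error is at most $6\gamma+\eta\leq\varepsilon$.

\medskip\noindent\emph{The list.}
Compare two accurate samples that both fall in the second case. Their functions $q$ differ by at most $2\eta$, and at most $2h$ nodes contribute to either sum. So the sums differ by at most $4h\eta/\gamma<1$, and the values of $j$ differ by at most one.

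If $j\geq1$, then $q(B_\tau)>\gamma>2\eta$, since otherwise the sum would be at most $j-1$. Thus the node $\tau$ of one sample lies on the path of the other, and equal values of $j$ give equal nodes. Hence at most two nodes $\tau$ occur over all accurate samples.

Suppose that two accurate samples give the same $\tau$, and add types $v\neq v'$ to $A_\tau$, respectively. In the first sample both types have mass more than $4\gamma-2\eta>2\gamma$, which contradicts \eqref{eq:q}. The same holds if the two samples coincide. So each node gives at most two sets $T$. Together with $c$ itself, there are at most five outputs.
\end{proof}

\subsection{Intersection-Closed Classes}

The extremal class below consists of sets on which the closure algorithm \citep{helmbold90}, run in a fixed order, makes no false positive prediction.

\begin{proof}[Proof of Theorem~\ref{t:d}]
Call a set \emph{feasible} if it is contained in a concept of $\C$, and let $\cl(S)$ be the smallest concept that contains a feasible set $S$. Fix a linear order on $[n]$, write $S_{<x}=\{y\in S:y<x\}$, and define
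\[
\E=\{z\text{ feasible}:\ \text{for all }x,\ x\in\cl(z_{<x})\Rightarrow x\in z\}.
\]
Clearly $\C\subseteq\E$. For a feasible set $S$, build $z^S$ by scanning the domain in order, and including $x$ if $x\in S$ or $x\in\cl(z^S_{<x})$. By induction along the order, $z^S\subseteq\cl(S)$, so $z^S\in\E$. By the same induction, every $z\in\E$ that contains $S_{<x}$ also contains $z^S_{<x}$.

Let $S$ be shattered by $\E$; in particular, it is feasible. For $x\in S$, choose $z\in\E$ with $z\cap S=S\setminus\{x\}$. Then $x\notin\cl(z_{<x})\supseteq\cl(z^S_{<x})$. Hence
\[
S=\{x\in z^S: x\notin\cl(z^S_{<x})\}.
\]
So $S\mapsto z^S$ is an injection from the shattered sets to $\E$, and $\E$ is extremal. We also obtain
\begin{equation}\label{eq:new}
x\notin\cl(S_{<x})\qquad\text{for all }x\in S.
\end{equation}
The closures of the initial segments of $S$ thus form a strict chain, and $|S|\leq H$.

Now choose the order at random. In any feasible set $S$, the points $x$ with $x\notin\cl(S\setminus\{x\})$ form a set that is shattered by $\C$. Indeed, the required traces are given by intersections of $\cl(S)$ and the concepts $\cl(S\setminus\{x\})$. So there are at most $d$ such points. Choosing the elements from last to first, at most $d^s$ orderings of a feasible set of size $s$ satisfy \eqref{eq:new}. For $s=\lfloor3\sqrt{dn}\rfloor+1$, the expected number of such sets that satisfy \eqref{eq:new} is at most
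\[
\binom ns\frac{d^s}{s!}\leq\Bigl(\frac{9dn}{s^2}\Bigr)^s<1.
\]
Hence some order gives $\vc(\E)\leq3\sqrt{dn}$. This proves the first item.

For the second item, a chain in the closure of $\C_{k,n}$ lies inside some $c_g$. By \eqref{eq:meet}, it corresponds to a chain of intersections of zero sets of $\Sy_h$, where $h=k-1$. Let $Z\neq V_h$ be such an intersection. Let $\tau$ be the last common ancestor of the nodes $\tau(e)$, over all $e\neq0$ with $Z\subseteq Z(e)$.

By Lemma~\ref{l:path}, $A_\tau\subseteq Z\subseteq A_\tau\cup V_\tau$. If $Z$ contained two types of $V_\tau$, they would lie in $B_\sigma$ for a child $\sigma$ of $\tau$, and $\sigma$ would be a later common ancestor. So $|Z\setminus A_\tau|\leq1$. As $Z$ grows, $\tau$ can only move down the tree. The chain therefore has at most two proper sets for each of the $h+1$ levels, followed possibly by $V_h$. The height is at most $2(h+1)=2k$.
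\end{proof}

\section{Discussion of the Main Proof}\label{sec:proof-discussion}\label{sec:discussion}

The proof applies the Sauer-Shelah-Perles inequality to the host twice. The first application shows that, on a typical concept $c_g$, the host can erase everything outside a zero set while keeping the pattern on that zero set. The second bounds the number of patterns obtained by stopping such erasures midway. Each step needs only one path between two concepts. This is why the argument applies to all partial cubes, whereas that of \citet{chase24} needs the contractibility of cube complexes.

Topological arguments also give much less for covers. List replicability is subadditive under unions \citep{blondal26}, so a cover of $\C$ by $K$ extremal classes of dimension less than $k$ satisfies $Kk\geq\lr(\C)$. For our classes the right side is at most $5$, while in fact $K\geq n^{4^{-k}}$.

The rate $\log\log n$ comes from the exponential growth of $\dim G_h$. By the proof of Proposition~\ref{p:system}, the zero sets form a weak hierarchy in the sense of \citet{bandelt89}. Equivalently, every intersection of the subspaces $W_v$ is already the intersection of two of them. So in each set $U$, some single type accounts for at least half of the codimension imposed by all of $U$, and the host may choose that type. This suggests that a substantially faster rate needs an argument that goes beyond Definition~\ref{def:depth}.

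Finally, our classes fail already at the first step of the hierarchy that leads from general classes, through partial cubes, to extremal classes. The second step costs nothing in dimension two, since every partial cube of VC dimension two extends to an extremal class of VC dimension two \citep{chepoi20}.

\begin{open}
Is there a function $f$ such that every partial cube of VC dimension $d$ is contained in an extremal class of VC dimension at most $f(d)$?
\end{open}

\end{document}
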